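\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\CH}{\mathcal H}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Frob}{\operatorname{Frob}}
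\newcommand{\tr}{\operatorname{tr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Mazur's principle for $U(1,n-1)$ Shimura varieties\\ without the Taylor--Wiles hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We determine the parahoric levels at a split prime $p$ from which an irreducible mod $l$ Galois representation arises in the cohomology of a $U(1,n-1)$ Shimura variety, the level away from $p$ being fixed. They are exactly the levels allowed by the residual monodromy operator. We make no assumption on $n$, on $p$ modulo $l$, on the Frobenius eigenvalues, on the level at $l$, or on torsion in cohomology. The residual image need not be adequate, and the representation may become reducible over the $l$th cyclotomic extension. Outside an explicit list of exceptional cases, this proves a sharp form of a conjecture of Helm.

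\section{Introduction}

Level lowering for modular forms begins with the following result.

\begin{theorem}[Mazur's principle (\cite{Ri}, Theorem 6.1)]
Let $l$ be an odd prime and let $p\nmid Nl$ be a prime with $p\not\equiv1 \pmod l$. An irreducible mod $l$ representation that comes from a weight two form on $\Gamma_0(Np)$, and is unramified at $p$, also comes from a form on $\Gamma_0(N)$.
\end{theorem}

Ribet \cite{Ri} showed how to dispense with the congruence condition on $p$. Helm \cite{He} asked for the analogous statement for unitary groups.

To describe the problem, let $F=EF^+$ be a CM field with $E$ imaginary quadratic, and let $X_U$ be a Shimura variety of the kind studied in \cite{HT}, of dimension $n-1$. Let $\pp$ be a prime of $F$ at which the group is $\GL_n$. For a composition $\lambda$ of $n$, let $\Gamma_\lambda\subset\GL_n(F_\pp)$ be the parahoric subgroup with block sizes $\lambda$, and let $\lambda^t$ be the conjugate partition. Suppose that $\rb$ arises from a level $U^\pp\Gamma_{1,\dots,1}$. Inertia at $\pp$ then acts through a unipotent element, whose Jordan type we call $\nu$. If $\rb$ arises from level $U^\pp\Gamma_\lambda$, then $\nu\le\lambda^t$ in the dominance order.

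Helm conjectured that the number of blocks can be reduced whenever the order of nilpotence of the residual monodromy allows it. He proved this for $n=3$, assuming that the localized cohomology is torsion-free and lies in the middle degree. He also assumed that the Frobenius eigenvalues are distinct (to reach $\Gamma_3$), or that $l\nmid q_\pp^2-1$ (to reach $\Gamma_{1,2}$).

There have since been two approaches for general $n$. Boyer \cite{Bo2,Bo3} extended the geometric argument. In \cite{Bo3} he reaches the optimal level when $[F(\zeta_l):F]>n$ and the semisimplification of $\rb$ at $\pp$ is multiplicity free. Automorphy lifting theorems allow one to change the level with no condition at $\pp$ (\cite{BLGGT}, Theorem 4.4.1; \cite{BG}). These results require a potentially diagonalizable automorphic lift and the Taylor--Wiles hypothesis, in the form that $l>2(n+1)$ and $\rb$ is irreducible over $F(\zeta_l)$. For inert primes and $n=3$, see \cite{Fu}.

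Our main result (Theorem~\ref{thm:main}) is that
\begin{center}
\emph{$\rb$ arises from level $U^\pp\Gamma_\lambda$ if and only if $\nu\le\lambda^t$,}
\end{center}
under the following hypotheses, which are in force throughout the paper.
\begin{itemize}
\item[(H1)] $l\ne 2,p$; the representation $\rb$ is absolutely irreducible, is not isomorphic to $\rb(1)$, and is not induced from a subgroup of index divisible by $l$.
\item[(H2)] Either $\rb$ is absolutely irreducible over $F(\zeta_l)$, or all places of $F^+$ above $l$ split in $F$.
\end{itemize}
Thus, if $l\neq p$ splits in $E$ and $[F(\zeta_l):F]>n$, \emph{irreducibility is the only hypothesis}. Also, for any odd $l\ne p$ with $\zeta_l\notin F$, however small, every irreducible $\rb$ that is not induced is covered.

In the proof we add many Taylor--Wiles primes, without trying to kill the residual dual Selmer group. We raise the level at three auxiliary primes, so that the locus of induced representations becomes small. We then move between local components at $\pp$, and finally remove the auxiliary primes. Each change of level takes place at a characteristic zero point of the patched space, where $q_v$ has infinite order and the weight spectral sequence can be analyzed.

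The closest precedent is the work of Dotto and Thorne \cite{DT} in rank two. They combine a tame form of the argument of Skinner and Wiles \cite{SW} with auxiliary Steinberg primes, which are removed by Mazur's principle following Khare and Thorne \cite{Th2}. Patching with ultrafilters is due to Scholze \cite{Sc}, and producing characteristic zero points by a dimension count goes back to B\"ockle and Khare--Wintenberger. Level raising is deduced from vanishing of cohomology in \cite{Ya}, and Lemma~\ref{lem:cocycle} is a characteristic $l$ relative of an idea in \cite{Th3}.

We expect absolute irreducibility to suffice for every $l\ne p$, but we do not prove this. The theorems of Helm and Boyer cover some $\rb$ excluded by (H1) or (H2), under their local hypotheses. Hypothesis (H2) is used only in Lemma~\ref{lem:localdim}.

\section{Unitary Shimura varieties}\label{sec:basic}

Let $n\ge2$ and let $G/\QQ$ be a unitary similitude group as in \cite{HT}, \S I.7. It is attached to a division algebra $D$ of degree $n$ over $F$, which is split or a division algebra at each place, and is a division algebra at some place. It is quasi-split at the primes that do not split in $E$, and has signature $(1,n-1)$ at one real place and $(0,n)$ at the others. As in \cite{He}, the prime $p$ below $\pp$ splits in $E$ and is unramified in $F^+$, and $D$ is split above $p$. We fix a sufficiently small level $U^\pp$ away from $\pp$, containing the factor $\ZZ_p^\times$.

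Let $\OO$ be the ring of integers of a large finite extension of $\QQ_l$, with residue field $k$. Let $m$ be a maximal ideal of the algebra of Hecke operators at good primes split in $E$, with Galois representation $\rb$. We say that $\rb$ \emph{arises from level $U$} if $H^{n-1}(X_{U,\overline F},\OO)_m[1/l]\ne0$.

The center of $G$ gives a character of $G_E$ with values in $\operatorname{Aut}(X_U)$. We twist all Galois actions by it so as to remove the similitude character of \cite{HT}, VI.2.1. The twist is unramified at $\pp$ and affects neither our hypotheses nor our conclusion. Write $\epsilon$ for the cyclotomic character and $\CG_n$ for the group of \cite{CHT}.

\begin{proposition}\label{prop:classical}
The groups $H^i(X_{U,\overline F},\overline\QQ_l)_m$ vanish for $i\ne n-1$. For $i=n-1$ the semisimplification is a sum of terms $\rho_\pi\otimes\pi^U$, where $\rho_\pi$ lifts $\rb$, and:
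\begin{enumerate}
\item $\rho_\pi$ extends to a totally odd homomorphism $G_{F^+}\to\CG_n$, with multiplier independent of $\pi$;
\item if $v\nmid l$ lies over a prime split in $E$ and $D_v$ is split, then $\pi_v$ is generic and corresponds to $\rho_\pi|_{G_{F_v}}$, monodromy included;
\item above $l$, the $\rho_\pi$ have Hodge--Tate weights $0,\dots,n-1$, and become semistable over an extension that does not change when $U$ is shrunk away from $l$.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite{HT}, VI.2 and VII.1, together with \cite{TY} and, for the sign, \cite{BC}. For the uniformity in (3), the universal abelian scheme has potentially good reduction, so it extends over a semistable alteration of $X_U$. Its level covers prime to $l$ are \'etale over this alteration, and the semistable comparison theorem applies to all of them.
\end{proof}

Let $\CH_v$ be the Iwahori--Hecke algebra of $\GL_n(F_v)$, and write $q=q_v$. We recall its modules over an algebraically closed field of characteristic zero \cite{Ze}, labelled by eigenvalues of geometric Frobenius as in (2).

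A \emph{line} is a coset of $q^\ZZ$, and a \emph{segment} is a set $\Delta=\{\alpha,q\alpha,\dots,q^{t-1}\alpha\}$. Two segments are \emph{linked} if their union is a segment different from both. The simple modules $L(\fa)$ are indexed by multisegments, with $L(\Delta)=\St(\Delta)$ a Steinberg module. We write $\St(\fa)$ for the product of the $\St(\Delta)$, $\Delta\in\fa$. Multisegments are ordered so that replacing a linked pair by its union and intersection makes a multisegment larger. This is the closure order on monodromy operators. We use the following standard facts.
\begin{itemize}
\item[(Z1)] $L(\fa)\times L(\fb)$ contains $L(\fa+\fb)$, and its other constituents have larger multisegments. Modules decompose canonically as products according to lines.
\item[(Z2)] If $\Delta,\Delta'$ are linked, then $\St(\Delta)\times\St(\Delta')$ and $\St(\Delta')\times\St(\Delta)$ are nonsplit of length two, with the same constituents in opposite orders.
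\item[(Z3)] If the segments of $\fa$ have lengths $\mu$, then $L(\fa)$ has a $\Gamma_{\mu^t}$-fixed vector. If $L(\fa)$ is generic, it has a $\Gamma_\lambda$-fixed vector exactly when $\mu\le\lambda^t$.
\end{itemize}

\section{Local Galois representations}\label{sec:local}

Let $v\nmid l$ be a place of $F$ at which inertia acts unipotently on $\rb$. A local lift of $\rb$ is a pair of matrices $(\Phi,\Sigma)$ with $\Sigma\Phi=\Phi\Sigma^q$. Let $X_v$ be the reduced subscheme of the spectrum of the framed deformation ring on which $\Sigma$ is unipotent. It contains every point of the special fiber. Put $N=\Sigma-1$; in characteristic zero we use $N=\log\Sigma$ instead.

The \emph{type} of $x\in X_v$ is the Jordan type of $N$ at $x$. The \emph{defect} of $x$ is
$$\delta_v(x)=\#\{\text{Jordan blocks of }N\}-\#\{\text{lines containing an eigenvalue of }\Phi\}.$$
It is nonnegative, because each such line contains an eigenvalue of $\Phi$ on $\coker N$. It can only increase under specialization. A geometric point $x$ of characteristic zero also has a multisegment $\fa_v(x)$. If $\eta$ specializes to $x$, then $\fa_v(\eta)$ specializes to a multisegment $\ge\fa_v(x)$.

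For $\Sigma$ in Jordan form, the possible $\Phi$ form a torsor under the centralizer of $\Sigma$. Hence the pairs of a given type form a smooth $\OO$-scheme of relative dimension $n^2$. Its preimage in $X_v$, which we call a stratum, is regular. The irreducible components of $X_v$ are therefore the closures of the connected components of the strata, and are $\OO$-flat of dimension $n^2+1$. The stratum through the closed point is closed; we call it $X_v^{\min}$.

\begin{lemma}\label{lem:strata}
\begin{enumerate}
\item In each fiber of $X_v$ over $\OO$, the locus $\delta_v\ge j$ has codimension at least $j$.
\item A point $x$ with $\delta_v(x)=0$ lies on a unique component, whose generic type is the type of $x$.
\item At points of codimension at most one in the special fiber, $\ker N$ and $\coker N$ are cyclic under $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The action on $\coker N$ maps the torsor above smoothly onto a parabolic subgroup of $\GL(\coker N)$. Thus the eigenvalues on $\coker N$ vary independently, which gives (1). Each component of the discriminant divisor of a parabolic subgroup contains a regular unipotent element, so the noncyclic elements have codimension at least two. The same applies to $\ker N$, giving (3).

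For (2), let $x$ lie on a component of generic type $\mu$. Its eigenvalues form a union of segments of lengths $\mu_i$, and $\mu$ has no more parts than the type of $x$. As $\delta_v(x)=0$, each line carries exactly one of these segments, so $x$ has type $\mu$. Uniqueness follows from regularity of the stratum.
\end{proof}

Call a point of characteristic zero \emph{elementary} if its segments lie on distinct lines, except for one pair, which is linked.

\begin{proposition}\label{prop:connected}
Any two components of $X_v$ are joined by a chain of components in which consecutive members meet at an elementary point of codimension one that lies on no third component.
\end{proposition}

\begin{proof}
The special fiber of the framed deformation ring has dimension $n^2$ and is defined by $n^2$ equations in $2n^2$ variables. It is thus connected in codimension one. Each of its generic points lies on just one component of $X_v$, by Lemma~\ref{lem:strata}. So it is enough to join the components passing through a point $\xi$ of codimension one in the special fiber.

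Exactly one of these has the type of $\xi$ as its generic type. Let $Z$ be another. We shall find a point $x\in Z$ of codimension one that specializes to $\xi$ and has type smaller than the generic type of $Z$.

Let $A$ be a local ring of the normalization of $Z$ above $\xi$. Take $j\ge0$ minimal such that the rank of $N^{j+1}$ drops at $\xi$. Then $N^jA^n$ is a direct summand of $A^n$. The complex $N:N^jA^n\to N^jA^n$ is homotopy equivalent to a complex $a:A^r\to A^r$, with $a$ nonzero but residually zero. The relation
$$N\Phi=\Phi(1+\Sigma+\dots+\Sigma^{q-1})N$$
gives an endomorphism of this complex. By Lemma~\ref{lem:strata}(3), both terms are cyclic under it. So $a$ is a map $A[T]/(P_1)\to A[T]/(P_2)$ given by multiplication by a polynomial $a(T)$, with $P_1,P_2$ monic.

Since $A$ is normal, the monic greatest common divisor $P$ of $a(T)$ and $P_2$ lies in $A[T]$. The rank of $a$ drops precisely where the resultant of $a(T)/P$ and $P_2/P$ vanishes. This resultant is a nonzero nonunit, and a minimal prime over it gives $x$.

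By Lemma~\ref{lem:strata}(1) and (2), $x$ has characteristic zero and $\delta_v(x)=1$. The multisegment $\fa_v(x)$ is not maximal, so $x$ is elementary. The stratum through $x$ gives a component of smaller type that contains $\xi$, and we can repeat the argument with it.

It remains to see that only two components pass through $x$. Consider the variety $\Phi N\Phi^{-1}=q^{-1}N$ in characteristic zero. Along the stratum of $x$, the cokernel of its Jacobian matrix is the cokernel of $\Ad\Phi-q^{-1}$ on the vector bundle $\mathfrak{gl}_n/[N,\mathfrak{gl}_n]$. This bundle is dual to the centralizer of $N$. A map between two Jordan blocks that commutes with $N$ and multiplies eigenvalues by $q$ exists only when the segments are linked. It then exists in just one direction and is unique up to scalar. Hence the determinant of $\Ad\Phi-q^{-1}$ has a simple zero at $x$.

The variety is therefore locally a hypersurface $fg=0$ in a smooth variety, where $f=0$ is the stratum and $g$ restricts to a uniformizer on it. So $g=0$ is regular at $x$, and there are two branches. Both remain regular on passing to $X_v$.
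\end{proof}

\section{Global Galois representations}\label{sec:global}

Choose places $w_1,w_2,w_3,u$ of $F$ above four distinct good primes that split completely in $F(\zeta_l)$, such that $\rb$ is trivial at each of them. Put
$$P=\{\pp,w_1,w_2,w_3,u\},\qquad \delta=\delta_{w_1}+\delta_{w_2}+\delta_{w_3}+\delta_u .$$
Let $S$ consist of the places of $F^+$ below $P$, above $l$, or above the bad primes for $G$ and $U^\pp$. Fix an extension $\overline r:G_{F^+}\to\CG_n(k)$ of $\rb$. All deformations will have the multiplier of Proposition~\ref{prop:classical}. By (H1), neither $\operatorname{ad}\overline r$ nor $\operatorname{ad}\overline r(1)$ has nonzero $G_{F^+}$-invariants.

We have defined $X_v$ for $v\in P$. For the other $v\in S$ prime to $l$, let $X_v$ be the whole framed deformation space. It is flat of pure relative dimension $n^2$ \cite{DHKM}. For $v\mid l$, let $X_v$ be the closure of the lifts satisfying Proposition~\ref{prop:classical}(3). It is flat of pure relative dimension $n^2+[F_v^+:\QQ_l]\binom n2$ \cite{Ki,BG}. Let $X$ be the completed product of the $X_v$. After enlarging $\OO$, its components are the products $Z=\prod Z_v$ of components (\cite{BLGHT}, Lemma 3.3).

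Fix a nonprincipal ultrafilter on the positive integers $s$. A \emph{Taylor--Wiles datum} is a sequence of degree one places $w_s$ of $F$, with $q_{w_s}\equiv1\pmod l$ and $q_{w_s}\to1$ in $\ZZ_l$, together with an eigenvalue $\alpha$ of $\rb(\Frob_{w_s})$. Write $e_\alpha(g)$ for the spectral idempotent of a matrix $g$ belonging to the eigenvalues that lift $\alpha$. As in \cite{Th1}, we require that a generator of inertia at $w_s$ act by
$$1+y\,e_\alpha(\Frob_{w_s})$$
for a scalar $y$.

Let $Q$ be a finite set of such data. For each $s$, its places are to have residue characteristics distinct from each other and from those of $S$. Let $R_{Q,s}$ be the resulting deformation ring, with no condition at $S$. These rings have bounded embedding dimension, so the completion $R_Q$ of their ultraproduct is Noetherian. It is an algebra over the power series ring $\Lambda$ over $\OO$ in the $|Q|$ variables $y$. It carries a representation of the ultrapower $\Gamma$ of $G_{F^+}$. Let $\Gamma_F\subset\Gamma$ be the ultrapower of $G_F$, and let $\Gamma_\infty$ be the kernel of $\epsilon:\Gamma_F\to\ZZ_l^\times$. By a diagonal argument, the image of $\Gamma_\infty$ in $\GL_n(R_Q)$ is compact.

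Let $Y_Q\subset\spec R_Q$ be the closed subscheme defined by the local conditions $X$. If $Q\subset Q'$, then $Y_Q$ is cut out of $Y_{Q'}$ by the $|Q'|-|Q|$ new variables. Framing at $S$ adds free variables and gives a map $Y_Q\to X$. We suppress the framing, and subtract these variables from all dimensions in $Y_Q$.

We next describe the induced loci. Let $\overline G^0$ be the subgroup of $\rb(\Gamma_\infty)$ generated by the elements of order prime to $l$. The quotient $\rb(G_F)/\overline G^0$ is an extension of a cyclic group by an $l$-group. Hence the irreducible projective representations of its subgroups in characteristic $l$ have dimension one. By Clifford theory, $\rb|_{\overline G^0}$ is a sum of pairwise distinct irreducibles, say $b_0$ of them. By (H1), $l\nmid b_0$. So $G_F$ permutes them simply transitively through the Galois group of a subfield of $F(\zeta_l)$.

For $b\mid b_0$, let $L_b$ be the subfield of degree $b$ over $F$, and let $\omega_b$ be a faithful character of $\operatorname{Gal}(L_b/F)$. Let $\fg_b$ be the algebra spanned by $\rb(G_{L_b})$; it is block diagonal, with $b$ blocks of size $d=n/b$. Let $Y_Q^b$ be the closed subset of the special fiber of $Y_Q$ on which $\rho\cong\rho\otimes\omega_b$.

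The intertwiner has order prime to $l$, and can be diagonalized. So $Y_Q^b$ is the space of characteristic $l$ deformations, satisfying our local conditions, with values in the normalizer of $\fg_b$ in $\CG_n$. This deformation problem is governed by $\fg_b$, a self-dual direct summand of $\operatorname{ad}\overline r$. Let $X^b$ be the corresponding product of local framed spaces.

\begin{lemma}\label{lem:localdim}
The locus $\delta\ge j$ in $X^b$ has dimension at most $|S|\dim\fg_b+[F^+:\QQ]\,b\binom d2-j$.
\end{lemma}

\begin{proof}
For $b=1$ this follows from the dimensions above and Lemma~\ref{lem:strata}. Let $b>1$. A local lift amounts to the following data for each orbit of the decomposition group on the blocks. If the orbit has size $f$ and stabilizer $G_{K}$, we have a $\GL_d$- or $\CG_d$-valued lift $\sigma$ of $G_K$, and $(f-1)d^2$ free parameters.

Away from $l$, the lifts $\sigma$ form a space of dimension $d^2$ \cite{DHKM}. At the four auxiliary places the orbits are trivial, and the proof of Lemma~\ref{lem:strata}(1) shows that $\delta\ge j$ costs $j$ dimensions.

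Above $l$, (H2) ensures that $\sigma$ is $\GL_d$-valued. We use the stacks $\mathcal X_d$ of \cite{EG}. The framed deformation rings are versal for them, the potentially semistable substacks have algebraic special fiber (\cite{EG}, \S4.8), and $\mathcal X_{d,\mathrm{red}}$ has dimension $[K:\QQ_l]\binom d2$ (\cite{EG}, Theorem 6.5.1).

Let $A$ be the ring of a reduced component of our local space. The map $\operatorname{Spf}A\to\mathcal X_n$ lands in one of these special fibers, so it extends to $\spec A$. Restrict to $G_K$. The automorphism of order $b$ whose eigenspaces are the blocks also extends to $\spec A$, since the diagonal of $\mathcal X_n$ is representable. Thus $\sigma$ defines a map $\spec A\to\mathcal X_d$. It factors through $\mathcal X_{d,\mathrm{red}}$, because $A$ is reduced. Hence $\sigma$ lies in a closed subspace of its framed deformation space of dimension $d^2+[K:\QQ_l]\binom d2$. Summing gives the result.
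\end{proof}

Put $e_b=|Q|-\sum_{v\mid\infty}\dim\fg_b^{c_v}$. Complex conjugation either swaps two blocks, or acts on a block by minus the adjoint for a symmetric or alternating form. Thus
\begin{equation}\label{eq:arch}
e_b\le|Q|-[F^+:\QQ]\,b\tbinom d2,\qquad\text{with equality for }b=1.
\end{equation}
Write the framed global ring for $\fg_b$ as $R^{\mathrm{loc}}[[x_1,\dots,x_g]]/I$, where $R^{\mathrm{loc}}$ is the completed tensor product of the unrestricted local rings at $S$. Let $B^b_Q\subset Y_Q^b$ be the locus where the Jacobian matrix of $I$ has rank less than $g-e_b$. For $b=1$, the same condition defines $B_Q\subset Y_Q$, with special fiber $B^1_Q$.

The map $R^{\mathrm{loc}}\to R^{\mathrm{loc}}[[x]]$ is regular. Near a point outside $B^b_Q$, some $g-e_b$ elements of $I$ therefore define a scheme that is flat over $R^{\mathrm{loc}}$ with regular fibers. With Lemma~\ref{lem:localdim} and \eqref{eq:arch}, this gives
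\begin{equation}\label{eq:good}
\dim V\le|Q|-j\quad\text{for every irreducible closed }V\subset Y_Q^b\cap\{\delta\ge j\}\text{ not contained in }B_Q^b.
\end{equation}

\begin{lemma}\label{lem:pres}
For $b=1$, the ideal $I$ is generated by $g-e_1$ elements. Hence $Y_Q\to X$ is flat with regular fibers outside $B_Q$. If $Z\subset X$ is closed, stable under conjugation and of pure codimension $c$, then every component of its preimage $Y_Q(Z)$ has dimension at least $1+|Q|-c$.
\end{lemma}

\begin{proof}
Frame $R_{Q,s}$ at $S$ and at the $w_s$. Since $H^0(\operatorname{ad}\overline r(1))=0$, it has a presentation over the unrestricted local rings in which the relations outnumber the generators by $[F^+:\QQ]\binom n2$ (\cite{CHT}, \S\S2.2--2.3; \cite{BG}, \S4). Both numbers are bounded in $s$. Our local ring at $w_s$ has $n^2+1$ variables and one relation $(1+y)^{q_{w_s}-1}=1$, which disappears in the limit. Take the limit of the other relations, and set the framing variables at the $w_s$ to zero.
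\end{proof}

\begin{proposition}\label{prop:dim}
There is a set $Q$ such that:
\begin{enumerate}
\item the locus $\delta\ge j$ in the special fiber of $Y_Q$ has dimension at most $|Q|-j$, for all $j\ge0$;
\item the locus in $B^1_Q$ where two of $\Phi_{w_1},\Phi_{w_2},\Phi_{w_3}$ each have a single eigenvalue has dimension at most $|Q|-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $g\in\rb(\Gamma_\infty)$ and each eigenvalue $\alpha$ of $g$, put into $Q$ a set $Q_{g,\alpha}$ of $\dim Y_\emptyset+4n$ data with residual Frobenius $g$ and eigenvalue $\alpha$. Let $V_Q\subset Y_Q$ be the locus where, for some $(g,\alpha)$, all the variables of $Q_{g,\alpha}$ vanish. Then $\dim V_Q\le|Q|-4n$, and this persists when $Q$ grows. We claim that for any such $Q$ and any $b$ there is $Q'\supset Q$ with
\begin{equation}\label{eq:bad}
B^b_{Q'}\cap Y_Q\ \subset\ V_Q\cup\bigcup_{b\mid b',\ b'\ne b}Y_Q^{b'}.
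\end{equation}

Let $z$ be a $k'[[t]]$-point of $Y_Q^b$, with $k'$ finite, whose generic point is outside the right side. Put $\fg_{b,j}=\fg_b\otimes k'[t]/t^j$, with the Galois action given by $z$ for almost all $s$.

At $w_s$, the part of $\fg_{b,j}$ that is off-diagonal for $e_\alpha$ has no cohomology, and the rest is unramified. Hence the tangent condition has length $h^0+j$. Its annihilator consists of the unramified classes $c$ with $\tr(e_\alpha c(\Frob_{w_s}))=0$. By the Greenberg--Wiles formula, the kernel of the Jacobian matrix modulo $t^j$ has length $e_bj$ plus the length of the dual Selmer group, taken with no condition at $S$. Thus $z\notin B_{Q'}^b$ exactly when these dual Selmer groups are bounded in $j$. In particular, the left side of \eqref{eq:bad} decreases as $Q'$ grows.

Let $A$ be the algebra over $\overline{k'((t))}$ generated by the elements of $\rho_z(\Gamma_\infty)$ of finite order prime to $l$. These reduce to generators of $\overline G^0$, and $A$ is normalized by the irreducible group $\rho_z(\Gamma_F)$. So $A$ is block diagonal, with some number $b'$ of blocks, where $b\mid b'\mid b_0$ and $z\in Y_Q^{b'}$. By the choice of $z$ we have $b'=b$.

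Elements of order prime to $l$ with the same reduction are conjugate, by Schur--Zassenhaus. Since $z\notin V_Q$, for each spectral idempotent $e$ of such an element the group $\rho_z(\Gamma_\infty)$ contains some $1+ye$ with $y\ne0$. This has infinite order. So the hypotheses of the Appendix hold.

Let $D_j$ be the ultraproduct of the groups $H^1(\fg_{b,j}(1))$ of classes unramified outside $S$ and the places of $Q$. It is finite and embeds in $H^1(\Gamma,\fg_{b,j}(1))$. As $H^0$ vanishes, $D_j$ is the $t^j$-torsion of the Artinian module $D_\infty=\varinjlim D_j$. Consider on $D_\infty$ the functionals
$$c\mapsto\tr\bigl(e_\alpha(\rho_z(\gamma))\,c(\gamma)\bigr),\qquad\gamma\in\Gamma_\infty .$$
Suppose their common kernel is infinite. It then contains a divisible submodule, which gives a cocycle $c:\Gamma\to\fg_b\otimes k'[[t]](1)$ killed by all of them, with nontrivial class modulo $t$. By Lemma~\ref{lem:cocycle}, $c|_{\Gamma_\infty}$ is a coboundary in $A$. So $c$ comes from $H^1(\Gamma/\Gamma_\infty,Z(A)(1))$. This group is zero, because the abelian group $\Gamma/\Gamma_\infty$ acts on $Z(A)(1)$ by nontrivial characters of finite order prime to $l$. Thus $c$ is the coboundary of an element of $A$. That element is integral, as $\fg_b(1)$ has no invariants. This contradicts the nontriviality of $c$ modulo $t$.

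Therefore finitely many pairs $(\gamma,\alpha)$ have finite common kernel. For each, write $\gamma=(\gamma_s)$. Choose $w_s$ whose Frobenius agrees with $\gamma_s$ on $F(\zeta_l)$ and on every Galois extension of degree at most $s$ unramified outside $S$ and the $s$th places of $Q$. Adding these data removes $z$ from $B^b_{Q'}$. Points such as $z$ are dense in any closed subset minus the right side of \eqref{eq:bad}, so the claim follows by Noetherian induction.

For any closed local condition, the dimension of the corresponding locus in $Y_Q^b$, minus $|Q|$, does not increase when $Q$ grows. Apply the claim to the divisors $b$ of $b_0$ in decreasing order. Since $\delta\le4(n-1)$, it follows by induction from \eqref{eq:good} and \eqref{eq:bad} that $Y^b_Q\cap\{\delta\ge j\}$ has dimension at most $|Q|-j$. For $b=1$ this is (1).

On $Y_Q^b$ with $b>1$, each $N_{w_i}$ has at least two Jordan blocks. There the condition in (2) forces $\delta\ge2$. So (2) follows from the last application of \eqref{eq:bad}.
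\end{proof}

Fix this $Q$ and drop it from the notation. By (1), $\dim Y\le1+|Q|$. A component of $X_v$ is \emph{Steinberg} if its generic type is $(n)$.

\begin{corollary}\label{cor:irred}
Let $Z$ be a component of $X$ that is Steinberg at two of the $w_i$. Then $Y(Z)$ is irreducible of dimension $1+|Q|$, and $\dim (B\cap Y(Z))\le|Q|-1$.
\end{corollary}

\begin{proof}
As $q_{w_i}\equiv1\pmod l$, the bound follows from Proposition~\ref{prop:dim}(2). Pull $Y(Z)$ back to the normalization of $Z$. The result is cut out by $g-e_1$ equations in the spectrum of a complete local domain. By Grothendieck's connectedness theorem (\cite{BS}, \S19.2), it cannot be disconnected by removing a closed subset of dimension less than $|Q|$. By Lemma~\ref{lem:pres}, it is normal outside $B$ and has no component inside $B$. It is therefore irreducible.
\end{proof}

\section{The weight spectral sequence}\label{sec:weight}

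Let $U$ be obtained from $U^\pp$ by taking Iwahori level at all $v\in P$, and assume that $\rb$ arises from level $U^\pp\Gamma_{1,\dots,1}$.

Let $(w_s,\alpha)$ be a datum, with $\alpha$ of multiplicity $a$. Let $U_0(w_s)$ be the parahoric subgroup of type $(a,n-a)$. Let $U_1(w_s)$ be the kernel of the determinant of its first block, taken in the largest $l$-quotient of $k(w_s)^\times$. We localize at $m$, and at the maximal ideal of the Hecke algebra of the Levi subgroup that puts $\alpha$ in the first block and the other eigenvalues in the second.

We use two facts from \cite{Th1}, \S5, and \cite{MT}. First, the forms that survive at level $U_1(w_s)$ satisfy our local condition, with $1+y$ acting as a diamond operator. Second, the localized cohomology at level $U_0(w_s)$ is a localization of the cohomology at maximal level.

The second fact comes from an identity of Hecke operators, so it also applies to strata of special fibers. Indeed, complete the parahoric Hecke algebra at the residual central character, and let $e$ be the idempotent of our maximal ideal. The corner algebra of $e$ has rank one over the completed center, which is normal, so the two are equal. The composite of trace and pullback is the symmetrization of $e\prod_{i\le a<j}(X_i-qX_j)/(X_i-X_j)$, which is a unit.

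Let $C_s$ be the localized cohomology complex at level $U_1(w_s)$ for all data in $Q$, shifted so that the middle degree is $0$. It is perfect over the group ring of the diamond operators, and its minimal model has bounded rank. Taking limits of matrices along the ultrafilter gives a perfect complex $C$ over $\Lambda$. This construction is exact, and applies to any Hecke-equivariant complex of sheaves on a special fiber at $v\in P$.

Let $\TT_s$ be the commutative algebra acting on $C_s$ generated by the Hecke operators above, the diamond operators, and the centers of the $\CH_v$, $v\in P$. Then $\prod_s\TT_s$, $\Gamma_F$ and the $\CH_v$ act on $C$.

\begin{lemma}\label{lem:M}
Over an algebraic closure of $\operatorname{Frac}\Lambda$, the alternating sum of the cohomology of $C$ is the class of a true semisimple module $M$. Let $\TT$ be the image of $\prod_s\TT_s$ in $\End M$.
\begin{enumerate}
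\item There is a finite map $\spec\TT\to Y$, and every component of $\spec\TT$ has dimension $1+|Q|$.
\item If $e$ is a product of parahoric idempotents at places of $P$, then $\dim eM=\dim eH^{n-1}(X_{U,\overline F},\overline\QQ_l)_m$.
\item At a geometric generic point $\eta$ of $\spec\TT$, the eigenspace $M_\eta$ is $\rho_\eta$-isotypic. If it has a $\Gamma_\lambda$-fixed vector at $v\in P$, then $N_v$ has at least $\max\lambda_i$ Jordan blocks at $\eta$. If $\delta_v(\eta)=0$, it is $\St(\fa_v(\eta))$-isotypic.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:classical}, $C_s[1/l]$ is a projective module in degree $0$, of rank independent of $s$. So the alternating trace on $C$ is a limit of pseudocharacters of this dimension. It is therefore the trace of a semisimple module $M$ \cite{Ro}. Evaluating the trace of $e$ at $y=0$ gives (2).

Suppose a sequence of operators $a=(a_s)$ kills the semisimplification of each $C_s[1/l]$. Then $\tr(aa'\mid M)=0$ for every operator $a'$, so $a$ kills $M$. By \cite{CHT}, Lemma 2.1.12, $R_{Q,s}$ maps to the quotient of $\TT_s$ acting on that semisimplification. Hence the ultraproduct of the $R_{Q,s}$ maps to $\TT$, compatibly with the local conditions, and $\Gamma_F$ acts on $M$ through $M_n(\TT)$. As $\TT$ is finite and torsion-free over $\Lambda$, this gives (1) and the first claim of (3).

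By (Z3), the idempotent of $\Gamma_\lambda$ kills the minors of $\Sigma_v-1$ of size $n+1-\max\lambda_i$ at finite level, hence on $M$. This is the second claim. Finally, the center of $\CH_v$ acts through the eigenvalues of $\Phi_v$. If $\delta_v(\eta)=0$, any multisegment with this support other than $\fa_v(\eta)$ has more segments. It is then excluded by (Z3) and the second claim.
\end{proof}

We now turn to the geometry at $v\in P$, where $X_U$ has strictly semistable reduction \cite{TY}. Let $\CP_t$ be the constant sheaf on the disjoint union of the $t$-fold intersections of components of the special fiber, shifted by $n-t$. Let $j_t$ be the inclusion of the open part of this union. That open part is finite over a Newton stratum, and so is affine \cite{GK}.

\begin{theorem}[Rapoport--Zink \cite{RZ}, Saito \cite{Sa}, Boyer \cite{Bo1}]\label{thm:boyer}
The monodromy filtration of the perverse sheaf of nearby cycles has graded pieces $\CP_t(-i)$, $0\le i<t\le n$, and $N$ maps $\CP_t(-i)$ identically to $\CP_t(-i+1)$ for $i>0$.

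After inverting $l$, $\CP_t$ is, Hecke-equivariantly, the Iwahori-invariant part of a sheaf induced from the parabolic subgroup of type $(t,n-t)$. The inducing sheaf is $\St_t$ tensored with the constant sheaf on a closed stratum of the Drinfeld tower, on which $\GL_t(F_v)$ acts by powers of Frobenius through the valuation of the determinant. The cones of $j_{t!}j_t^*\CP_t\to\CP_t\to Rj_{t*}j_t^*\CP_t$ are filtered by twists of sheaves of the same form with $t'>t$, in which $\St_{t'}$ is replaced by a representation with the same cuspidal support.
\end{theorem}

The rational statements concern finitely many morphisms of sheaves on one variety. They hold integrally up to a fixed power of $l$, and the same power works on all the Taylor--Wiles covers. They therefore apply to the patched complexes after inverting $l$.

Let $x$ be a geometric point of $\spec\TT[1/l]$, with residue field $\kappa$. Let $H_x$ be the generalized $x$-eigenspace in $H^*(C\otimes^{\mathbb L}_\Lambda\kappa)$, and let $H_x[\alpha]$ be the generalized $\alpha$-eigenspace of $\Phi_v$ in it. For $\Delta=\{\beta,\dots,q^{t-1}\beta\}$, let $\CE(\Delta)$ be the generalized $(x,\beta)$-eigenspace in the corresponding cohomology of $\CP_t$. Theorem~\ref{thm:boyer} gives spectral sequences of Hecke modules
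\begin{equation}\label{eq:ss}
E_1=\bigoplus_{\Delta\ni\alpha}\CE(\Delta)\ \Longrightarrow\ H_x[\alpha],
\end{equation}
with the following properties.
\begin{itemize}
\item[(a)] Each $\CE(\Delta)$ lies in a single column. In each degree it has a filtration with quotients $\St(\Delta)\times L(\fb)$.
\item[(b)] The map $N^i:H_x[q^i\alpha]\to H_x[\alpha]$ induces the identity on $\CE(\Delta)$ if $\Delta$ contains $\alpha$ and $q^i\alpha$.
\item[(c)] Suppose the eigenvalues of $\rho_x(\Phi_v)$ contain no longer segment on the line of $\Delta$. Then $\CE(\Delta)$ is concentrated in degree $0$.
\end{itemize}
For (c), note that the two cones in the theorem contribute nothing. So $\CE(\Delta)$ is computed both by the cohomology and by the compactly supported cohomology of a smooth affine variety, and Artin vanishing applies.

Call $x$ \emph{admissible} if it has characteristic zero, $N_u=0$ at $x$, and $\delta_u(x)=0$.

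\begin{lemma}\label{lem:free}
If $x$ is admissible, then $H_x$ lies in degree $0$. Up to semisimplification it is the specialization of the sum of the $M_\eta$ with $\eta$ specializing to $x$. If $\alpha,\beta$ are simple eigenvalues of $\rho_x(\Phi_v)$, then $H_x[\alpha]\cong H_x[\beta]$ as modules over $\bigotimes_{v'\in P}\CH_{v'}$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:ss} and (c) at $u$. The $x$-part of $C$ over the strict henselization of $\Lambda$ is then a free module in degree $0$, which gives the first two claims. By Lemma~\ref{lem:M}, the image of $\kappa[\Gamma_F]$ in $\End H_x$ has $\rho_x$ as its only simple module. The two spectral idempotents are primitive in this algebra, hence conjugate in it.
\end{proof}

The next lemma is our form of Mazur's argument.

\begin{lemma}\label{lem:mazur}
Let $x$ be admissible, and let $e$ be a product of parahoric idempotents at places of $P\setminus\{v\}$. Let $\alpha$ be a simple eigenvalue of $\rho_x(\Phi_v)$.
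\begin{enumerate}
\item The minimal multisegments occurring in $eE_1$ and in $eH_x[\alpha]$ are the same. Each occurs in only one $e\CE(\Delta)$.
\item Suppose $\beta=q^i\alpha$ is another simple eigenvalue, with $i>0$, and $N^i$ kills the $\beta$-eigenline of $\rho_x$. Then no such minimal multisegment has a segment containing both $\alpha$ and $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fa$ be minimal in $eE_1$, and suppose $L(\fa)$ occurs in a quotient $\St(\Delta)\times L(\fb)$ as in (a). Then $\fa=\Delta+\fb$ by (Z1). So $\Delta$ is the unique segment of $\fa$ containing $\alpha$. Thus $L(\fa)$ occurs in one column only, and survives to the abutment. This proves (1).

Suppose $\beta\in\Delta$ as well. By Lemma~\ref{lem:free} and (1), $L(\fa)$ occurs only in $e\CE(\Delta)$ in both spectral sequences. By (b), it does not occur in the cokernel of $N^i:eH_x[\beta]\to eH_x[\alpha]$. On the other hand, $eH_x$ has a composition series with quotients $\rho_x\otimes L$, and this map is zero on each of them. So the topmost occurrence of $L(\fa)$ survives in the cokernel, a contradiction.
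\end{proof}

\begin{proposition}\label{prop:both}
Let $x$ be admissible and elementary at $v$. Put $\fa=\fa_v(x)$, and let $\fa^+$ be the unique larger multisegment. Suppose $\delta_v(\eta)=0$ for every generic point $\eta$ of $\spec\TT$ specializing to $x$. Then each of $\fa$ and $\fa^+$ is the specialization of $\fa_v(\eta)$ for some such $\eta$.
\end{proposition}

\begin{proof}
Let $\Delta',\Delta''$ be the linked pair and $\Delta$ their union. The endpoints $\alpha\in\Delta'$ and $\beta=q^i\alpha\in\Delta''$ of $\Delta$ are simple eigenvalues. By Lemmas~\ref{lem:M} and~\ref{lem:free}, each $\eta$ contributes to the class of $H_x[\alpha]$ a multiple of either
$$[\St(\fa)]=[L(\fa)]+[L(\fa^+)]\qquad\text{or}\qquad[\St(\fa^+)]=[L(\fa^+)].$$
If only the second kind occurred, $\fa^+$ would be minimal, contrary to Lemma~\ref{lem:mazur}(2).

Suppose that only the first kind occurs. By Lemma~\ref{lem:mazur}(1), every multisegment in $E_1$ is $\fa$ or $\fa^+$. So for $\alpha$ there are at most two terms. The term $\CE(\Delta')$ is filtered by copies of $\St(\Delta')\times\St(\Delta'')\times L$, where $L$ comes from the other lines. The term $\CE(\Delta)$ has only the constituent $L(\fa^+)$, and lies in degree $0$ by (c). Since $L(\fa)$ and $L(\fa^+)$ have equal multiplicity in $H_x[\alpha]$, Euler characteristics give $\CE(\Delta)=0$.

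Thus $H_x[\alpha]$ is filtered by copies of $\St(\Delta')\times\St(\Delta'')\times L$. In the same way, $H_x[\beta]$ is filtered by copies of $\St(\Delta'')\times\St(\Delta')\times L$. By (Z2), these two nonzero modules have no common simple quotient. This contradicts Lemma~\ref{lem:free}.
\end{proof}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Suppose that $\rb$ satisfies (H1) and (H2) and arises from level $U^\pp\Gamma_{1,\dots,1}$. Let $\nu$ be the Jordan type of a generator of $\rb(I_\pp)$. Then $\rb$ arises from level $U^\pp\Gamma_\lambda$ if and only if $\nu\le\lambda^t$. In particular, if $\rb$ is unramified at $\pp$, it arises from level $U^\pp\GL_n(\OO_{F,\pp})$.
\end{theorem}

\begin{remark}
If $N^r=0$ on $\rb$, then $\nu^t$ has at most $r$ parts, so $\rb$ arises from a parahoric level with at most $r$ blocks. This is the reduction in the number of blocks conjectured in \cite{He}. The formal conjecture there also asks that the new parahoric subgroup contain the old one, and this requirement must be dropped. For $\nu=(2,2,2)$, the levels $\Gamma_{2,2,2}$ and $\Gamma_{3,3}$ occur, but no parahoric subgroup properly containing $\Gamma_{2,2,2}$ does.
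\end{remark}

\section{Proof of the main theorem}

The condition $\nu\le\lambda^t$ is necessary by (Z3), since Jordan types can only decrease under reduction. We prove sufficiency in three steps. Call a component $Z$ of $X$ \emph{automorphic} if $Z_u$ is the unramified component and some component of $\spec\TT$ maps into $Y(Z)$.

\medskip\noindent\emph{Step 1: some automorphic $Z$ is Steinberg at $w_1,w_2,w_3$.}
Every generic point $\eta$ of $\spec\TT$ has $\delta(\eta)=0$. Indeed, the special fiber of its closure has dimension $|Q|$, and Proposition~\ref{prop:dim}(1) applies. By Lemma~\ref{lem:M}(2) and (3), some $\eta$ has $N_u=0$. Choose such an $\eta$ with the least total number of Jordan blocks at the $w_i$.

Suppose $\eta$ has at least two segments at some $w=w_i$. Over a finite extension of the local domain $\TT/\eta$, let $\beta$ be the last element of one segment and $\alpha$ the first element of another. Then $q_w\beta-\alpha$ is nonzero. It is a nonunit, as $q_w$, $\alpha$ and $\beta$ all reduce to $1$. Let $x$ be a minimal prime over it.

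The closure of $x$ has dimension $|Q|$, and $\delta_w(x)\ge1$. By Proposition~\ref{prop:dim}(1), $x$ has characteristic zero and $\delta(x)=1$. So $x$ is admissible and elementary at $w$, with two adjacent segments. Proposition~\ref{prop:both} gives a generic point $\eta'$ specializing to $x$ with one block fewer at $w$. By Lemma~\ref{lem:strata}(2), it has the same types as $\eta$ at the other three auxiliary places. This contradicts the choice of $\eta$.

\medskip\noindent\emph{Step 2: changing components.}
Let $v\in P\setminus\{u\}$, and let $Z$ be automorphic and Steinberg at two of the $w_i$ different from $v$. We claim that $Z$ remains automorphic when $Z_v$ is replaced by any component $Z'_v$ of $X_v$.

By Proposition~\ref{prop:connected}, we may assume that $Z_v$ and $Z'_v$ are the only two components through an elementary point $\xi$ of codimension one. Let $Z_\xi\subset Z$ be the preimage of the closure of $\xi$, and let $x$ be a generic point of $Y(Z_\xi)$. Its closure has dimension at least $|Q|$ by Lemma~\ref{lem:pres}, so $x\notin B$ by Corollary~\ref{cor:irred}. By flatness, $x$ lies over $\xi$ and over the generic point of each $Z_{v'}$, $v'\ne v$.

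By Corollary~\ref{cor:irred}, $Y(Z)$ is the image of a component of $\spec\TT$. So $x$ lifts to an admissible point of $\spec\TT$. Any generic point of $\spec\TT$ specializing to it maps to a generic point of $Y$ outside $B$, and hence to a generic point of $X$. In particular it has $\delta_v=0$, and it lies over $Z_{v'}$ for all $v'\ne v$. By Proposition~\ref{prop:both}, both $Z_v$ and $Z'_v$ occur. This proves the claim.

\medskip\noindent\emph{Step 3: removing the auxiliary primes.}
In $X_{w_i}$, consider the locus where $\Sigma=1$ and $\Phi$ has eigenvalues $\alpha,q\alpha,\dots,q^{n-1}\alpha$ for some $\alpha$. Let $D_i$ be one of its components. As the characteristic polynomial map is flat, $D_i$ is $\OO$-flat of codimension $n-1$. In characteristic zero such a pair is a limit of pairs with regular $N$, so $D_i$ lies in a Steinberg component.

Apply Step 2 at each $w_i$ in turn, and then at $\pp$. We obtain an automorphic $Z$ with $Z_\pp=X_\pp^{\min}$, and with each $Z_{w_i}$ a Steinberg component containing $D_i$.

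Let $Z'\subset Z$ be obtained by replacing each $Z_{w_i}$ by $D_i$, and let $z$ be a generic point of $Y(Z')$. By Lemma~\ref{lem:pres}, its closure has dimension at least $1+|Q|-3(n-1)$. On this closure $\delta_{w_i}=n-1$ for each $i$. Proposition~\ref{prop:dim}(1) now shows that $z$ has characteristic zero and that $\delta_u(z)=0$.

By Corollary~\ref{cor:irred}, $z$ lifts to an admissible point on a component of $\spec\TT$ mapping onto $Y(Z)$. The generic point $\eta$ of this component lies over the generic point of $Z$, so it has type $\nu$ and defect $0$ at $\pp$. Let $e$ be the product of the idempotents of $\Gamma_\lambda$ at $\pp$ and of $\GL_n(\OO_{F,u})$. Since $\nu\le\lambda^t$, Lemma~\ref{lem:M}(3) and (Z3) give $eM_\eta\ne0$. Hence $eH_z\ne0$ by Lemma~\ref{lem:free}.

At $w_1$, the representation $\rho_z$ is unramified with distinct eigenvalues. By Lemma~\ref{lem:mazur}(2), a minimal multisegment of $eH_z$ at $w_1$ consists of singletons. By (Z3), $eH_z$ therefore has a vector fixed by $\GL_n(\OO_{F,w_1})$. Multiply $e$ by the corresponding idempotent, and repeat the argument at $w_2$ and $w_3$.

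The resulting $e$ is the idempotent of the level $U^\pp\Gamma_\lambda$, and $eH_z\ne0$. So $eM\ne0$ by Lemma~\ref{lem:free}. By Lemma~\ref{lem:M}(2), $\rb$ arises from level $U^\pp\Gamma_\lambda$. This proves Theorem~\ref{thm:main}.

\section{Appendix: A substitute for adequacy}

Let $K$ be a local field of odd characteristic $l$, and let $\Gamma_0\subset\GL_n(\OO_K)$ be a compact subgroup. An \emph{$l'$-element} or \emph{$l'$-subgroup} is one of finite order prime to $l$. Every $l'$-subgroup of a continuous quotient of $\Gamma_0$ is the image of an $l'$-subgroup. Let $H$ be the identity component of the Zariski closure of $\Gamma_0$ over $\overline K$. We assume:
\begin{itemize}
\item the $l'$-elements of $\Gamma_0$ generate an algebra $A=\bigoplus_j\End(V_j)$ containing $\Gamma_0$, where $\overline K^n=\bigoplus V_j$;
\item the residual representation of the group they generate is semisimple and multiplicity free;
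\item for each spectral idempotent $e$ of an $l'$-element, the cocharacter $t\mapsto1-e+te$ lands in $H$.
\end{itemize}

\begin{lemma}\label{lem:big}
$H$ contains $\prod_j\SL(V_j)$.
\end{lemma}

\begin{proof}
Let $J$ be an $l'$-subgroup. The algebra $\overline K[J]\subset A$ is spanned by spectral idempotents. Their cocharacters generate a smooth connected subgroup of $\overline K[J]^\times$ with full Lie algebra, so $\overline K[J]^\times\subset H$. In particular the $V_j$ are irreducible for $H$, and $H$ is reductive. Fix $j$ with $d=\dim V_j\ge2$.

Write $V_j$ as a tensor product according to the simple factors of $H$. A cocharacter with two weights is noncentral in just one tensor factor. Nonscalar idempotents in different tensor factors are not orthogonal, so each $l'$-element acts through a single factor. If there were two factors, the product of nonscalar $l'$-elements from each would violate this. So exactly one simple factor of $H$ acts on $V_j$. Its highest weight $\omega$ satisfies $\langle\omega-w_0\omega,e\rangle=1$ for the dominant conjugate $e$ of any noncentral idempotent cocharacter.

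Suppose some $\overline K[J]$ contains three orthogonal idempotents with sum $1$, all nonzero on $V_j$. They give three such coweights with sum zero. The solutions of $\langle\omega-w_0\omega,e\rangle=1$ are listed in \cite{De}, 1.3.9. Suppose $V_j$ is not the standard representation in type $A$ or its dual. Then, up to a diagram automorphism, the possible $e$ are the $\pm\varepsilon_i$ (types $A_r$ with $r\ge3$, $B$, $D$) or the $(\pm\frac12,\dots,\pm\frac12)$ (types $C$, $D$). In neither case can three of them sum to zero. So $H$ acts on $V_j$ through a group containing $\SL(V_j)$.

Otherwise every $\overline K[J]$ acts on $V_j$ through $\overline K$, $\overline K\times\overline K$ or $M_2(\overline K)$. Each $l'$-element then has two eigenvalues on $V_j$, counting a scalar twice. Let $\psi$ and $\chi$ be the sum and product of their Teichm\"uller lifts. On each $l'$-subgroup these are characters. By Brauer's characterization of characters, $\psi$ is a virtual Brauer character of the residual image of $\Gamma_0$, and $\chi$ is a linear character. The Brauer character $\varphi$ of $V_j$ satisfies
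$$\varphi+\chi\overline\varphi=d\psi .$$
Since $\varphi$ is multiplicity free, $d=2$. Again we obtain $\SL(V_j)$ with its standard representation.

Finally, suppose the same simple factor acts on $V_i$ and $V_j$, with $i\ne j$. Then $V_j$ is isomorphic to $V_i$ or to its dual for this factor. In the dual case with $d\ge3$, a nonscalar idempotent $e$ on $V_i$ acts as $1-e^t$ on $V_j$. This is impossible for three orthogonal idempotents.

In the remaining case, nonscalar idempotents act identically on $V_i$ and $V_j$. Hence so do the $l'$-elements that are nonscalar there. Multiplying by one of these shows the same for the scalar ones. This contradicts the first assumption.
\end{proof}

\begin{lemma}\label{lem:cocycle}
Let $\Gamma'$ be a group mapping onto $\Gamma_0$, and let $c:\Gamma'\to A$ be a cocycle. Suppose $\tr(e_\alpha(\gamma)c(\gamma))=0$ for all $\gamma\in\Gamma'$ and all residual eigenvalues $\alpha$. Then $c$ is a coboundary.
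\end{lemma}

\begin{proof}
Let $\widetilde H$ be the identity component of the Zariski closure of the image of $\gamma\mapsto(1+\varepsilon c(\gamma))\gamma$ in $A[\varepsilon]^\times$, where $\varepsilon^2=0$. Let $W\subset A$ be the reduced identity component of the kernel of $\widetilde H\to H$. Let $\Gamma_1\subset\Gamma'$ be a normal subgroup of finite index that is residually trivial and maps into $\widetilde H$. Its image is dense. We first show that $W=0$.

Fix $\gamma$ and $\alpha$, and let $r_j$ be the rank of $e_\alpha(\gamma)$ on $V_j$. These ranks are constant on $\gamma\Gamma_1$. Consider the elements $(1+\varepsilon a)g$ of $\gamma\widetilde H$ for which $g$ has distinct eigenvalues on each $V_j$. By Lemma~\ref{lem:big} they form a dense open set. On it we have the regular function $\prod_e\tr(ea)$, where $e$ runs over the idempotents of $A$ of ranks $(r_j)$ that commute with $g$. This function vanishes on $\gamma\Gamma_1$, hence identically.

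Translate $a$ by $W$. As $W$ is irreducible, some such $e$ is orthogonal to $W$. As $W$ is $H$-stable, it is orthogonal to every idempotent of ranks $(r_j)$. As $\gamma$ and $\alpha$ vary, these idempotents span $A$. Indeed, their span contains each $\mathfrak{sl}(V_j)$, and the traces of the $V_j$ are linearly independent on $l'$-elements. So $W=0$.

Thus $\widetilde H$ is reductive. A simple rational module of a connected reductive group has no nontrivial self-extension (\cite{Ja}, II.2.12). After subtracting a coboundary, we may therefore assume that $c$ vanishes on $\Gamma_1$. Then $c=(c_j)$ is a homomorphism into the center of $A$.

Multiply the hypothesis by $\alpha$ and sum over $\alpha$. This gives
$$\sum_jc_j(\gamma)\,\overline{\tr(\gamma\mid V_j)}=0,$$
where the bar denotes reduction to the constant field. We may replace $\gamma$ by $\gamma\gamma'$ for any $\gamma'\in\ker c$. The reduction of $\ker c$ contains all residual $l'$-elements, so it spans the block diagonal algebra generated by them, in which the idempotents of the $V_j$ lie. Hence the functions $\gamma'\mapsto\overline{\tr(\gamma\gamma'\mid V_j)}$ are linearly independent, provided $\gamma$ preserves each irreducible residual summand. For such $\gamma$ we get $c(\gamma)=0$.

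In Section~\ref{sec:global}, every element of $\Gamma_\infty$ preserves each summand, since $l\nmid b_0$. We include this among the standing assumptions of the Appendix. Then $c=0$.
\end{proof}

\end{document}
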